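\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[a4paper,top=2.5cm,bottom=2.5cm,left=2cm,right=2cm]{geometry}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\escpr}[1]{\langle#1\rangle}
\newcommand{\II}{\mathrm{II}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hau}{\mathcal{H}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\intt}{int}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The Alexandrov problem in the Finsler Heisenberg group]{The Alexandrov problem for large mean curvature in the Finsler Heisenberg group $\hh^n$}
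\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Heisenberg group $\hh^n$ with the left-invariant Finsler structure given by a smooth, uniformly convex body $K\subseteq\rr^{2n+1}$ which is symmetric with respect to the horizontal hyperplane. For every $H$ larger than a constant depending only on $K$, we prove that there is exactly one closed, connected, embedded hypersurface of constant mean curvature $H$, up to left translations. Nothing is assumed about its topology, area, diameter or stability. In particular, the Alexandrov problem in $\mathrm{Nil}_3$ has a positive answer for large mean curvature. The proof rests on a sharp inequality of Heintze--Karcher type.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the classification of closed embedded hypersurfaces with constant mean curvature (CMC) in the Heisenberg group $\hh^n$. A convex body $K\subseteq\rr^{2n+1}\equiv T_0\hh^n$ with the origin in its interior defines a left-invariant, possibly asymmetric, norm. The perimeter of a bounded open set $\Om$ with $C^2$ boundary is then
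\[
P_K(\Om)=\int_{\partial\Om}\|N\|_{K,*}\,d\sigma,
\]
where $N$ and $\sigma$ are the Riemannian outer unit normal and area. Its first variation is the mean curvature $H=\divv(\pi_K(N))$, where $\pi_K$ is the gradient of the dual norm. Throughout the paper we assume that
\begin{equation}\label{hyp}
K\text{ is of class }C^\infty_+\text{ and is invariant under }(z,t)\mapsto(z,-t).
\end{equation}
Up to an automorphism, every left-invariant Riemannian metric on $\hh^n$ is of this form. Finsler perimeters with this symmetry were used by Giovannardi, Pinamonti, Pozuelo and Verzellesi \cite{GPPV} to approximate the sub-Finsler perimeter and to construct CMC $t$-graphs, with the isoperimetric problem as a motivation.

Our main result is Theorem \ref{th:main}. It states that there is $H_0=H_0(K)$ such that, for each $H\geq H_0$, \emph{all closed, connected, embedded hypersurfaces of constant mean curvature $H$ are left translates of a single convex sphere $\partial W_H$.} It follows from Theorem \ref{th:HK}, where we show that
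\begin{equation}\label{int:HK}
\int_{\partial\Om}\Big((2n+1)\|N\|_{K,*}-\escpr{N,T}\escpr{\pi_K(N),T}\Big)\,d\sigma\geq(2n+2)\,\bar H\,|\Om|
\end{equation}
whenever the mean curvature of $\partial\Om$ is bounded from below by a constant $\bar H\geq H_0$. Here $T$ is the vertical vector field. Equality holds only for disjoint unions of translates of $W_{\bar H}$.

In Euclidean space the classification is Alexandrov's theorem \cite{Al}, which was extended to anisotropic perimeters in \cite{HLMG}. The reflection in \eqref{hyp} is not an automorphism of $\hh^n$, and the method of moving planes is not available. Whether a closed embedded CMC surface in the Riemannian group $\hh^1=\mathrm{Nil}_3$ must be one of the rotational spheres of \cite{To,FMP} is known as the \emph{Alexandrov problem} in $\mathrm{Nil}_3$, see \cite{FM}. The case of genus zero was settled by Abresch and Rosenberg \cite{AR}. To our knowledge, the problem was open in arbitrary genus for every value of $H$. Corollary \ref{cor:nil} solves it for $H\geq H_0$, in every dimension.

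In the sub-Riemannian setting, closed CMC surfaces of class $C^2$ in $\hh^1$ were classified by Ritor\'e and Rosales \cite{RR}, and the sub-Finsler analogues of Pansu's spheres were found in \cite{PR,FMRS}. Recent preprints of Chen, Kao and Lien give a proof of Pansu's conjecture \cite{CKL1,CKL2} and classify stable CMC boundaries \cite{CKL3}. The Alexandrov problem asks for the same rigidity for all critical points. Fogagnolo, Pinamonti and Verzellesi \cite{FPV} have shown that Pansu's spheres are not optimal for the usual form of the Heintze--Karcher inequality, which involves $\int 1/H$. Notice that \eqref{int:HK} involves only a lower bound for $H$.

We do not solve the problem in full. The constant $H_0$ is not explicit, and the range $H<H_0$ remains open. If $K$ is flattened by a factor $\eps$ in the vertical direction, our condition becomes $\eps H\geq H_0$, so that the sub-Finsler limit $\eps\to0$ is not covered.

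Although $\hh^n$ is almost Euclidean at the scale $1/H$, the result cannot be obtained by a local perturbation of Alexandrov's theorem. Indeed, it fails in the quotient of $\hh^n$ by a vertical translation, which contains closed embedded CMC tubes with arbitrarily large $H$. Moreover, the known compactness theorems for almost-CMC boundaries \cite{CM,DMMN,JN} require a bound on the area, and they allow chains of spheres. The global information that we use is the Minkowski formula given by the dilations, which says that CMC boundaries realize equality in \eqref{int:HK}. There are two obstacles to proving \eqref{int:HK}.

First, the dilations are not isotropic, so \eqref{int:HK} does not reduce to the classical inequality of \cite{HK,MR} even in the Euclidean limit. We write its deficit as the sum of the classical deficit and a vertical term, and we estimate the latter along the vertical chords of $\Om$ (Proposition \ref{prop:chords}). This estimate is an infinitesimal form of continuous Steiner symmetrization \cite{Br}, which has been applied to Euclidean hypersurfaces in \cite{LYY}. It is also related to the positive flux lemma of \cite{KKS}.

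Second, the classical deficit is only nonnegative up to an error proportional to the area. A thin neck between two almost round pieces gains much less than this error. We therefore isolate the almost round pieces, which we call \emph{lobes}, by means of inscribed bodies, as is done with parallel sets in \cite{JN}. We complete each lobe to a convex body of class $C^{1,1}$. On this body the errors coming from the two terms of the deficit cancel, up to a small fraction of the area added in the completion. The added area is in turn controlled by the part of $\partial\Om$ which lies in no lobe, where there is a definite gain. No constant depends on the number of lobes.

The paper is organized as follows. Section \ref{sc:prel} contains the notation and the Minkowski formula. In Section \ref{sc:model} we construct the model hypersurface and estimate the hypersurfaces close to it. Section \ref{sc:chords} deals with the inequality along vertical chords. Section \ref{sc:apriori} contains the \emph{a priori} estimates for mean convex domains and the construction of the lobes. Theorems \ref{th:HK} and \ref{th:main} are proved in Section \ref{sc:main}.

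\section{Preliminaries}\label{sc:prel}

\subsection{Notation}
We let $n\geq1$ and $m=2n$. Points of $\rr^{m+1}$ are written $p=(z,t)$, and vectors are written $\xi=(\xi_h,\xi_t)$. We set $\xi^*=(\xi_h,-\xi_t)$, and $F(z)=(-y,x)$ for $z=(x,y)$. Positive constants $c,C$, and the constants implicit in $O(\cdot)$, depend only on $K$. The symbol $\omega(\tau)$ stands for a nonnegative function, depending only on $K$, which tends to $0$ as $\tau\to0$.

\subsection{Minkowski norms}
A convex body is of class $C^\infty_+$ if its boundary is smooth with positive principal curvatures. We fix $K$ as in \eqref{hyp}, with $0\in\intt K$. We write $\|\cdot\|$ for its gauge, $\Phi=\|\cdot\|_{K,*}$ for its support function, and $\pi=\nabla\Phi$. Thus $\pi(\xi)$ is the point of $K$ which maximizes $\escpr{\xi,\cdot}$, and $D^2\Phi(\xi)$ is positive definite on $\xi^\perp$. By \eqref{hyp}, $\pi(\xi^*)=\pi(\xi)^*$. The support function of any other bounded convex set $U$ is denoted by $h_U$.

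\subsection{The Heisenberg group}
For $\tau\geq0$ we consider the group law
\[
(z,t)*(z',t')=\big(z+z',\,t+t'-\tau\escpr{F(z),z'}\big).
\]
The group $\hh^n$ corresponds to $\tau=1$, and Euclidean space to $\tau=0$. A left-invariant frame is given by $Z_i=\partial_{z_i}-\tau F_i\partial_t$ for $i\leq m$ and $Z_{m+1}=T=\partial_t$. A covector at $p=(z,t)$ with Euclidean components $\nu$ has components
\[
A_p\nu=(\nu_h-\tau\nu_tF(z),\nu_t)
\]
in this frame. We have $p*q=p+A_p^{T}q$ and $p^{-1}=-p$. Both left and right translations are volume-preserving affine maps. In particular, they preserve convexity.

\subsection{Finsler perimeter and mean curvature}
Let $\Om$ be a bounded open set whose boundary $\Sigma$ is of class $C^2$ or $C^{1,1}$, with Euclidean outer unit normal $\nu$. We set
\[
N=\frac{A_p\nu}{|A_p\nu|},\qquad d\sigma=|A_p\nu|\,d\Hau^m,\qquad P(\Om)=\int_\Sigma\Phi(N)\,d\sigma,\qquad H=\sum_{i=1}^{m+1}Z_i\big(\pi_i(N)\big).
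\]
These quantities are left-invariant, and the first variation of $P$ along a vector field $Y$ is $\int_\Sigma H\escpr{Y,\nu}\,d\Hau^m$. We denote by $\II(p)$ the Euclidean second fundamental form of $p^{-1}*\Sigma$ at the origin, with the sign that makes it positive for convex bodies. The differential of $N$ at that point is $\II$ plus $\tau$ times a term depending only on $N$. Hence
\begin{equation}\label{eq:H}
H=\tr\big(D^2\Phi(N)\,\II\big)+\tau\, b(N)
\end{equation}
for a smooth function $b$.

The Euclidean homothety $p\mapsto p/\tau$ carries $\hh^n$ onto the group with parameter $\tau$, and it multiplies mean curvatures by $\tau$. \emph{Until Section \ref{sc:main} we therefore normalize $\bar H=m$ and let $\tau$ be small.} When $\tau=0$, the mean curvature of $\partial K$ is $m$.

\subsection{The Minkowski formula}
The dilation $(z,t)\mapsto(\lambda z,\lambda^2t)$ is an automorphism, and the image of $\Om$ has perimeter $\lambda^{m+2}\int_\Sigma\Phi(N_h/\lambda,N_t/\lambda^2)\,d\sigma$. Differentiating at $\lambda=1$ we obtain
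\begin{equation}\label{eq:mink}
\D(\Om):=\int_\Sigma\big((m+1)\Phi(N)-N_t\pi_t(N)\big)\,d\sigma-m(m+2)|\Om|=\int_\Sigma(H-m)\escpr{(z,2t),\nu}\,d\Hau^m.
\end{equation}
Since $\Phi(N)=\escpr{N,\pi(N)}$, we have $\D=\D_1+\D_2$, where
\[
\D_1(\Om)=m\big(P(\Om)-(m+1)|\Om|\big),\qquad \D_2(\Om)=\int_\Sigma\escpr{N_h,\pi_h(N)}\,d\sigma-m|\Om|.
\]
When $\tau=0$ the same computation applies to $(z,t)\mapsto(z,\lambda t)$ and gives
\begin{equation}\label{eq:mink0}
\D_2(\Om)=\int_\Sigma(H-m)\,t\,\nu_t\,d\Hau^m\qquad(\tau=0).
\end{equation}

\section{The model hypersurface}\label{sc:model}

Given a small function $v$ on $\partial K$, let $\Om_v$ be the body bounded by $\{(1+v(\theta))\theta:\theta\in\partial K\}$. Let $\M(\tau,v)$ be the mean curvature of $\partial\Om_v$, seen as a function on $\partial K$. This is a quasi-linear elliptic operator with smooth coefficients. The Jacobi operator $L=-D_v\M(0,0)$ is self-adjoint with respect to $d\mu=\Phi(\nu)\,d\Hau^m$, and $L1=m$. Its kernel is
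\[
\mathcal N=\{\escpr{a,\nu}/\Phi(\nu):a\in\rr^{m+1}\},
\]
the space of infinitesimal translations. Indeed, in terms of the variation $\phi=v\Phi(\nu)$ of the support function we have $Lv=\tr((D^2\Phi)^{-1}D^2\phi)$ on $\nu^\perp$. This is the linearized operator of the Minkowski problem, whose kernel consists of the linear functions \cite{CY}. We let $\Pi$ be the orthogonal projection of $L^2(\mu)$ onto $\mathcal N$.

The next lemma is the usual Lyapunov--Schmidt reduction, cf. \cite{Ye}.

\begin{lemma}\label{lm:model}
For small $\tau\geq0$ there is $v_\tau\in C^\infty(\partial K)$, depending smoothly on $\tau$, such that $v_0=0$, $\Pi v_\tau=0$ and $\M(\tau,v_\tau)=m$.
\end{lemma}
\begin{proof}
The implicit function theorem and elliptic regularity give $v_\tau$ with $\Pi v_\tau=0$ and $\M(\tau,v_\tau)-m=\escpr{a_\tau,\nu}/\Phi(\nu)$ for some $a_\tau\in\rr^{m+1}$. Perimeter and volume are left-invariant. Hence $\int(H-m)\escpr{Y,\nu}\,d\Hau^m=0$ on $\partial\Om_{v_\tau}$ for every right-invariant field $Y$. This is a homogeneous linear system for $a_\tau$, whose matrix tends to the positive definite matrix $\int_{\partial K}\nu\otimes\nu/\Phi(\nu)\,d\Hau^m$. Thus $a_\tau=0$.
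\end{proof}

We set $W=\Om_{v_\tau}$ and $L_\tau=-D_v\M(\tau,v_\tau)$. The body $W$ is of class $C^\infty_+$, and \eqref{eq:mink} gives
\begin{equation}\label{eq:cancel}
\D_1(W)+\D_2(W)=0.
\end{equation}

\begin{lemma}\label{lm:ell}
There are $\delta_*,s>0$ with the following property. Assume that $\tau\leq\delta_*$, $\|v\|_{C^{1,1}}\leq\delta_*$ and $\Pi v=0$. Let $w=v-v_\tau$, $H=\M(\tau,v)$ and $\eps\geq\int_{\partial\Om_v}|H-m|\,d\sigma$. Then $\Om_v$ is convex, with principal curvatures between $c$ and $C$, and
\begin{enumerate}
\item[(i)] $\|w\|_{W^{2,2}}^2\leq C\eps$ and $\|w\|_{W^{1,2}}\|w\|_{W^{2,2}}\leq C\eps^{1+s}$;
\item[(ii)] $\|L_\tau w+H-m\|_{L^1}\leq C\eps^{1+s}$;
\item[(iii)] $\big|\int_{\partial K}g\,w\,d\mu\big|\leq C\|g\|_{C^1}\,\eps$ for every $g\in C^1(\partial K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The curvature bounds are clear for small $\delta_*$. We may take $\eps=\int|H-m|\,d\sigma\leq C$. Write $|w|_k=\sum_{j\leq k}|\nabla^jw|$ and fix $q_0\in(\frac{2m}{m+2},2)$. We have $|Lw+H-m|\leq C\delta_*|w|_2$ and $\Pi w=0$. For small $\delta_*$, the $L^q$ estimates \cite[Chapter 9]{GT} give
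\[
\|w\|_{W^{2,q}}\leq C\|H-m\|_{L^q}\leq C\eps^{1/q},\qquad q\in\{q_0,2\}.
\]
Since $W^{2,q_0}\subseteq W^{1,2}$, we get (i) with $s=1/q_0-1/2$. The operator $\M$ is quasi-linear, so $|L_\tau w+H-m|\leq C|w|_1|w|_2$, and (ii) follows.

The map $(\phi,\psi)\mapsto L_\tau^*\phi+\psi$ from $C^{2,1/2}\times\mathcal N$ to $C^{0,1/2}$ is onto for $\tau=0$. It therefore has a uniformly bounded right inverse for small $\tau$. Writing $g=L_\tau^*\phi+\psi$ we obtain $\int gw\,d\mu=\int\phi\,L_\tau w\,d\mu$, and (iii) follows from (ii).
\end{proof}

\section{An inequality along vertical chords}\label{sc:chords}

Let $\mathcal R\subseteq\rr^m$ be the set of regular values of the projection $\Sigma\ni(z,t)\mapsto z$. If $\Sigma$ is of class $C^1$, this is an open set of full measure. For $z\in\mathcal R$, the vertical line over $z$ meets $\Om$ in finitely many segments, which we call \emph{chords}. Their upper and lower endpoints are locally graphs $t=u_\pm(z)$. The length of a chord is $\ell=u_+-u_-$, which we also regard as a function of either endpoint. At the endpoints we have $N\,d\sigma=\xi_\pm\,dz$, where
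\[
\xi_+=(q_+,1),\qquad \xi_-=(q_-,-1),\qquad q_\pm=\mp(\nabla u_\pm+\tau F).
\]
We set $\pi_\pm=\pi_h(\xi_\pm)$. The mean curvature at the endpoints is $H_\pm=\divv\pi_\pm$, and $\nabla\ell=-(q_++q_-)$. To each chord we associate the number
\begin{equation}\label{eq:Delta}
\Delta=\tfrac12\escpr{q_+-q_-,\pi_+-\pi_-}=\tfrac12\escpr{\xi_+-\xi_-^*,\pi(\xi_+)-\pi(\xi_-^*)}\geq0.
\end{equation}
The second equality uses \eqref{hyp}, and the sign comes from the convexity of $\Phi$. For a measurable set $G\subseteq\Sigma$ we put
\[
\mathcal S(\Om;G)=\int_{\mathcal R}\sum\Delta\,dz,
\]
where the sum runs over the chords above $z$ with both endpoints in $G$.

\begin{proposition}\label{prop:chords}
For every $\tau\geq0$ and every bounded open set $\Om$ with $C^2$ boundary $\Sigma$,
\begin{equation}\label{eq:chords}
\D_2(\Om)\geq\mathcal S(\Om;\Sigma)+\frac12\int_\Sigma(H-m)\,\ell\,|\nu_t|\,d\Hau^m.
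\end{equation}
Equality holds for convex bodies of class $C^{1,1}$ whose curvatures have a positive lower bound.
\end{proposition}
\begin{proof}
On $\mathcal R$ consider the bounded, compactly supported vector field $Y=\sum\ell\,(\pi_++\pi_-)$, where the sum runs over all chords. We have
\[
\divv Y=\sum\Big(\ell\,(H_++H_-)-2\escpr{q_+,\pi_+}-2\escpr{q_-,\pi_-}+2\Delta\Big)\in L^1(\mathcal R).
\]
Since $|\Om|=\frac12\int_\Sigma\ell|\nu_t|\,d\Hau^m$, inequality \eqref{eq:chords} follows from $\int_{\mathcal R}\divv Y\,dz\leq0$. If $\Om$ is convex as in the statement, then $\{\nu_t=0\}$ is a null set and $Y$ tends to zero at the boundary of the projection of $\Om$. The integral vanishes and we get equality.

In general, \eqref{eq:chords} passes to $C^2$ limits of embedded hypersurfaces, by dominated convergence and Fatou's lemma. By the multijet transversality theorem \cite{GG} we may thus assume that $\Sigma$ is smooth and has the following property. Outside a compact $\Hau^{m-1}$-null set, $\rr^m\setminus\mathcal R$ is a smooth hypersurface $\Gamma$, and over each point of $\Gamma$ there is exactly one critical point, which is a fold. The null set is removable for the divergence of a bounded field.

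The field $Y$ has one-sided limits along $\Gamma$. If a chord shrinks to a point at the fold, then $Y$ is continuous there. Otherwise a gap opens in a chord and splits it into an upper chord of length $\ell_1$ and a lower chord of length $\ell_2$. At the fold $N=\nu=(\nu_h,0)$, and $\nu_h$ is the normal to $\Gamma$ pointing to the side of the gap. Let $\pi_\pm$ refer to the endpoints of the undivided chord. The jump of $\escpr{Y,\nu_h}$ in the direction of $\nu_h$ is
\[
\ell_1\escpr{\pi_h(\nu)-\pi_-,\nu_h}+\ell_2\escpr{\pi_h(\nu)-\pi_+,\nu_h}\geq0,
\]
because $\pi(\nu)$ maximizes $\escpr{\nu,\cdot}$ on $K$. Hence the singular part of the distributional divergence of $Y$ is nonnegative. The total divergence is zero, so $\int_{\mathcal R}\divv Y\,dz\leq0$.
\end{proof}

\begin{lemma}\label{lm:chordsW}
Let $v$ be as in Lemma \ref{lm:ell}, let $G\subseteq\partial\Om_v$ be measurable, and set
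\[
\eps=\sigma(\partial\Om_v\setminus G)+\int_{\partial\Om_v}|H-m|\,d\sigma.
\]
If $\eps\leq\sqrt\tau$, then $\mathcal S(\Om_v;G)\geq\D_2(W)-\omega(\tau)\,\eps$.
\end{lemma}
\begin{proof}
By Lemma \ref{lm:ell}(i) and the $C^{1,1}$ bound, $\|v\|_{C^1}\leq\omega(\tau)$. The integrand of $\D_2(\Om_v)$ is a smooth function of $\tau$, $\theta$, $v$ and $\nabla v$. Therefore
\[
\D_2(\Om_v)=\D_2(W)+\int_{\partial K}g_\tau w\,d\mu+O(\|w\|_{W^{1,2}}^2),\qquad\|g_\tau-g_0\|_{C^1}\leq C\tau.
\]
Linearizing \eqref{eq:mink0} we find $\int g_0w\,d\mu=-\int_{\partial K}(Lw)\,t\nu_t\,d\Hau^m$. By Lemma \ref{lm:ell}(iii) and an integration by parts, we can replace $g_\tau$ by $g_0$, and then $L$ by $L_\tau$, with an error $O(\tau\eps)$. Parts (i) and (ii) of the same lemma now give
\[
\D_2(\Om_v)=\D_2(W)+\int_{\partial K}(H-m)\,t\nu_t\,d\Hau^m+O(\tau\eps+\eps^{1+s}).
\]
On $\partial K$ we have $t\nu_t=\ell|\nu_t|/2$ by \eqref{hyp}. The corresponding weight on $\partial\Om_v$, multiplied by the area element, differs from it by at most $\omega(\tau)$. The equality case of Proposition \ref{prop:chords} yields
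\[
\mathcal S(\Om_v;\partial\Om_v)\geq\D_2(W)-\omega(\tau)\eps.
\]

It remains to discard the chords with an endpoint outside $G$. The normals at the endpoints of a chord satisfy $|N_+-N_-^*|\leq\omega(\tau)$, since this difference vanishes for $K$ when $\tau=0$. By \eqref{eq:Delta}, $\Delta\leq\omega(\tau)(|\xi_+|+|\xi_-|)$. The curvature bounds imply that $|\nu_t|$ is comparable to $\ell$ at both endpoints, so that $|\xi_+|$ and $|\xi_-|$ are comparable. Since $d\sigma=|\xi_\pm|\,dz$, the discarded chords contribute at most $\omega(\tau)\,\sigma(\partial\Om_v\setminus G)$.
\end{proof}

\section{A priori estimates for mean convex domains}\label{sc:apriori}

In this section $\Om$ is a bounded open set with $C^2$ boundary $\Sigma$, and $H\geq m$ on $\Sigma$.

\subsection{Inscribed bodies}
We follow the method of \cite{HK,MR}, with balls replaced by the convex bodies $x*(rW)$, where $rW$ is a Euclidean multiple of $W$. This choice makes the estimates exact on $W$. For $x\in\Om$ we let
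\[
d(x)=\sup\{r>0:x*(rW)\subseteq\overline\Om\},
\]
and we set $d=0$ outside $\Om$. The function $d$ is continuous.

Let $\tau$ be small and $0<r\leq2$. For each unit vector $N$ there is exactly one point $y(N,r)\in\partial(rW)$ where the left-invariant normal is $N$. The function $y/r$ is smooth in $(N,r,\tau)$ up to $r=0$, and equals $\pi(N)$ for $\tau=0$. For $p\in\Sigma$ we set
\[
x(p,r)=p*y(N(p),r)^{-1}.
\]
The body $x(p,r)*(rW)$ is tangent to $\Sigma$ at $p$. It can be written as $p*B_r$, where $B_r$ depends only on $N=N(p)$ and has Euclidean outer normal $N$ at $0\in\partial B_r$. On the unit sphere we have
\begin{equation}\label{eq:radii}
D^2h_{B_r}=r\big(D^2\Phi+O(\tau)\big),\qquad\partial_rD^2h_{B_r}=D^2\Phi+O(\tau).
\end{equation}
Hence the bodies $B_r$ increase with $r$, and their boundaries meet only at $0$. We let $R_r=D^2h_{B_r}(N)|_{N^\perp}$, so that $R_r^{-1}$ is the second fundamental form of $B_r$ at $0$. We define
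\[
E=\II-R_1^{-1},\qquad\rho(p)=\sup\{r\leq2:p*B_r\subseteq\overline\Om\}.
\]
Since $\partial W$ has mean curvature $m$, \eqref{eq:H} gives
\begin{equation}\label{eq:HE}
H-m=\tr\big(D^2\Phi(N)E\big).
\end{equation}
If $r\leq\rho(p)$, then $d(x(p,r))=r$ and $\II\leq R_r^{-1}$. Combining this with $H\geq m$, \eqref{eq:radii} and \eqref{eq:HE}, we obtain
\begin{equation}\label{eq:Ebound}
\rho(p)\leq1,\qquad|E(p)|\leq C\,\frac{1-\rho(p)}{\rho(p)}.
\end{equation}
If $0<d(x)\leq2$, the body $x*(d(x)W)$ touches $\Sigma$ at some point $p$. Then $x=x(p,d(x))$ and $d(x)\leq\rho(p)$. By continuity, $d\leq1$ everywhere.

We now compute the Jacobian $J$ of $(p,r)\mapsto x(p,r)$ with respect to $d\sigma\,dr$. By left-invariance we may take $p=0$. The differential of $x(\cdot,r)$ has the form $M_0+M_1\II$, where $M_0$ and $M_1$ depend only on $(N,r,\tau)$, and $M_0$ is within $O(\tau)$ of the inclusion of $N^\perp$. It vanishes when $\Sigma=\partial B_r$. Hence it equals $M_0(I-R_r\II)$, and
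\begin{equation}\label{eq:J}
J=j(N,r,\tau)\det(I-R_r\II),
\end{equation}
where $j$ is smooth and $j=\Phi(N)$ for $\tau=0$. By the area formula, $|\Om|\leq\int_\Sigma\int_0^{\rho(p)}J\,dr\,d\sigma$. Therefore
\begin{equation}\label{eq:D1}
\D_1(\Om)\geq\int_\Sigma e\,d\sigma,\qquad e(p):=m\Big(\Phi(N)-(m+1)\int_0^{\rho(p)}J\,dr\Big).
\end{equation}

\begin{lemma}\label{lm:point}
There are a function $\eta(N)$ and a field of symmetric matrices $\Lambda(N)$, smooth in $(N,\tau)$ and vanishing for $\tau=0$, such that
\begin{equation}\label{eq:eta}
\int_{\partial W}\eta(N)\,d\sigma=\D_1(W)
\end{equation}
and the following holds. If $\delta$ is small, and $\tau$ is small depending on $\delta$, then
\begin{align}
e&\geq c\,\delta^{m+1}&&\text{where }\rho\leq1-\delta,\label{eq:ebad}\\
e&\geq\eta(N)+\tr(\Lambda(N)E)+c\,(H-m)&&\text{where }\rho>1-\delta.\label{eq:egood}
\end{align}
\end{lemma}
\begin{proof}
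Let $r\leq\rho(p)$. The eigenvalues of $I-R_r\II$ are nonnegative and $|\II|\leq C/r$. By \eqref{eq:H} and \eqref{eq:radii}, $\tr(R_r\II)\geq rm-C\tau$. The arithmetic-geometric mean inequality gives $J\leq\Phi(N)(1-r)^m+C\tau$. Thus $e\geq m\Phi(N)(1-\rho)^{m+1}-C\tau$, which proves \eqref{eq:ebad}.

Assume now that $\rho(p)>1-\delta$, so that $|E|\leq C\delta$. For $r\in[\frac12,1]$ we write $I-R_r\II=R_r(R_r^{-1}-R_1^{-1}-E)$. By \eqref{eq:radii}, $J>0$ if $1-r>C|E|$, and $|J|\leq C|E|^m$ otherwise. Since $m\geq2$, it follows that
\[
e\geq\tilde e(N,E)-C|E|^3,\qquad\tilde e(N,E):=m\Big(\Phi(N)-(m+1)\int_0^1J\,dr\Big).
\]
The function $\tilde e$ is a polynomial in $E$, with coefficients smooth in $(N,\tau)$. Set $S=D^2\Phi(N)E$. For $\tau=0$ we have $J=\Phi(N)\det((1-r)I-rS)$, and so
\[
\tilde e=\Phi(N)\Big(\tr S+\frac{\tr(S^2)-(\tr S)^2}{m-1}\Big)+O(|E|^3)\qquad(\tau=0).
\]
For general $\tau$, we define $\eta$ and $\Lambda$ by requiring that the affine part of $\tilde e$ be $\eta+\tr(\Lambda E)+\Phi\tr S$. The remaining terms change by $O(\tau|E|^2)$. We have $\tr(S^2)\geq c|E|^2$, and $0\leq\tr S=H-m\leq C\delta$ by \eqref{eq:HE}. This gives \eqref{eq:egood}.

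On $\partial W$ we have $E=0$ and $\rho=1$. Moreover, $x(\cdot,\cdot)$ is a bijection from $\partial W\times(0,1)$ onto $\intt W\setminus\{0\}$. Hence equality holds in \eqref{eq:D1}, and this is \eqref{eq:eta}.
\end{proof}

\subsection{The function $d$ near its maximal value}

\begin{lemma}\label{lm:smp}
Let $\kappa>0$. If $\tau$ and $1-d(0)$ are small enough, depending only on $K$ and $\kappa$, then $d(x)\leq1-\|x\|+\kappa$ for every $x\in K$.
\end{lemma}
\begin{proof}
Consider a sequence of domains $\Om_j$ with $\tau_j\to0$ and $d_j(0)\to1$. Along a subsequence, their complements converge locally in the Hausdorff sense to a closed set $Z$. This set does not meet $\intt K$, and it meets $\partial K$ because $d_j\leq1$. It suffices to show that $\partial K\subseteq Z$. Indeed, $x+rK\subseteq K$ only if $r\leq1-\|x\|$, and the claim then follows by contradiction.

Let $B$ be a smooth convex body whose interior does not meet $Z$, and let $q\in\partial B\cap Z$. Then the mean curvature of $\partial B$ at $q$, computed for $\tau=0$, is at least $m$. To see this, shrink $B$ slightly in the $C^2$ sense so that $q$ is the only contact point. Then dilate a smaller homothetic copy until it first touches $\partial\Om_j$, compare the curvatures there by \eqref{eq:H}, and let $j\to\infty$.

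Suppose that $Z_0=Z\cap\partial K$ is a proper subset of $\partial K$. Choose a smooth function $\zeta$ on $\partial K$ with no critical points on $Z_0$. For large $\lambda$, the function $\phi=e^{\lambda\zeta}$ satisfies $L\phi>m\phi$ on $Z_0$. Given a small $a>0$, decrease $\beta$ from $2a\max\phi$ until $\Om_{a\phi-\beta}$ first touches $Z$. This happens for some $\beta>0$, at a point lying over some $\theta_a\in\partial K$. We have $\beta\leq a\phi(\theta_a)$, and $\theta_a$ approaches $Z_0$ as $a\to0$. The mean curvature at the contact point is
\[
m-aL\phi(\theta_a)+m\beta+o(a)<m,
\]
which is a contradiction.
\end{proof}

\begin{lemma}\label{lm:convex}
There is $\delta_1>0$ with the following property. Let $0<\delta\leq\delta_1$, $\tau\leq\delta^2$, and let $x\in K$ satisfy $d(x)\geq1-\delta$. Then, in a neighborhood of $x$, the set $\{d\geq d(x)\}$ is contained in a closed Euclidean ball of radius $C\delta$ with $x$ on its boundary.
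\end{lemma}
\begin{proof}
The left translation by $x^{-1}$ has linear part $I+O(\tau)$, so we may assume $x=0$. Let $r=d(0)$ and $p\in\Sigma\cap\partial(rW)$. Let $\II_\Sigma$ and $\II_0$ be the Euclidean second fundamental forms of $\Sigma$ and $\partial(rW)$ at $p$. By \eqref{eq:Ebound} and \eqref{eq:radii},
\[
(1-\lambda^{-1})\,\II_0\leq\II_\Sigma\leq\II_0,\qquad\text{with }\lambda=\frac1{C\delta}.
\]
For $x'$ near $0$, let $q(x')\in\Sigma$ be the point near $p$ which has the same orthogonal projection on the tangent hyperplane at $p$ as $p+\lambda x'$. Let $\gamma$ be the gauge of $W$, and set $\psi(x')=\gamma(x'^{-1}*q(x'))$. Then $d\leq\psi$ and $\psi(0)=r$. Moreover, $\nabla\psi(0)=-\nabla\gamma(p)+O(\tau)$ and $|D^2\psi(0)|\leq C\lambda^2$. For a unit vector $a\perp\nabla\gamma(p)$ we have
\[
D^2\psi(0)(a,a)=|\nabla\gamma(p)|\big((\lambda-1)^2\II_0(a,a)-\lambda^2\II_\Sigma(a,a)\big)+O(\tau\lambda^2)\leq-c(\lambda-1)+C.
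\]
The same bound holds for $a\perp\nabla\psi(0)$, because $\tau\lambda^2\leq C$. If $\delta_1$ is small, the principal curvatures of $\{\psi\geq r\}$ at $0$ are therefore at least $c/\delta$.
\end{proof}

\subsection{The lobes}
We choose $\kappa\in(0,\frac18)$ small compared with $\delta_1$. We then choose $\delta\leq\kappa$ so small that Lemmas \ref{lm:point} and \ref{lm:smp} apply and that $\delta$ is small compared with $\delta_*$. Finally, we take $\tau$ small depending on $\delta$. All these choices depend only on $K$.

Let $U_1,U_2,\dots$ be the connected components of $\{d>1-\delta\}$. If $\rho(p)>1-\delta$, the curve $x(p,r)$, for $1-\delta<r\leq\rho(p)$, lies in one of them. We let $G_i$ be the set of points $p$ whose curve lies in $U_i$, and we call it a \emph{lobe}. Thus $\Sigma$ is the disjoint union of the lobes and of
\[
\mathcal B=\{p\in\Sigma:\rho(p)\leq1-\delta\}.
\]

\begin{proposition}\label{prop:lobes}
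There are finitely many lobes. For each of them there is a convex body $\Om_i\subseteq\overline\Om$, with boundary $\Sigma_i$, such that
\begin{enumerate}
\item[(i)] a left translate of $\Om_i$ has the form $\Om_v$, with $\|v\|_{C^{1,1}}\leq\delta_*$ and $\Pi v=0$;
\item[(ii)] $G_i\subseteq\Sigma_i$, and $\Sigma$ and $\Sigma_i$ have the same normal on $G_i$;
\item[(iii)] $\sum_i\sigma(\Sigma_i\setminus G_i)\leq C\sigma(\mathcal B)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a point $x_i$ in each $U_i$. We fix $i$ and translate $x_i$ to the origin.

\emph{Step 1. Convexity of $U_i$.} By Lemma \ref{lm:smp}, the set $U=K\cap\{d>1-\delta\}$ is contained in $2\kappa K$. On $2\kappa K$ we have $d\geq1-\delta_1$, because $(1-\delta)W\subseteq\overline\Om$. By Lemma \ref{lm:convex} with parameter $\delta_1$, the restriction of $d$ to a segment in $2\kappa K$ has no interior minimum. Hence $U$ is convex, and $U=U_i$. In particular $x_j\notin x_i*K$ for $j\neq i$, so the points $x_j$ are uniformly separated and their number is finite.

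By Lemma \ref{lm:convex} with parameter $\delta$, the convex set $U$ is locally supported at each boundary point by a ball of radius $C\delta$. Such a set is contained in each of these balls, by Blaschke's theorem (see \cite{WR} for non-smooth sets). Consequently $U$ has diameter at most $C\delta$, and $\nabla h_U$ is $C\delta$-Lipschitz near the unit sphere.

\emph{Step 2. Construction of $\Om_i$.} Set $r_0=1-\delta$, and let $\Om_i$ be the convex hull of the bodies $x*(r_0W)$ with $x\in\overline U$. Its support function is
\[
h(\nu)=\max_{x\in\overline U}\big\{\escpr{x,\nu}+r_0h_W(A_x\nu)\big\}.
\]
The gradient in $x$ of the expression in braces has the form $\nu+\tau g(x,\nu)$, with $g$ smooth. For $|\nu|=1$, every maximizer solves
\begin{equation}\label{eq:fix}
x=\nabla h_U\big(\nu+\tau g(x,\nu)\big).
\end{equation}
By the contraction principle, \eqref{eq:fix} has a unique solution $x(\nu)$, which is $C\delta$-Lipschitz in $\nu$. Thus
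\[
\nabla h(\nu)=x(\nu)*\big(r_0\nabla h_W(A_{x(\nu)}\nu)\big),\qquad\|h-\Phi\|_{C^{1,1}(\mathbb S^m)}\leq C\delta.
\]
Every point of $\Sigma_i$ therefore lies on one of the bodies $x*(r_0W)$. These bodies are convex, contain the origin and are contained in $\overline\Om$. Hence $\Om_i\subseteq\overline\Om$.

For small $a\in\rr^{m+1}$ we can write $a*\Om_i=\Om_{v_a}$, with $\|v_a\|_{C^{1,1}}\leq C(\delta+|a|)$ and $\Pi v_a=\escpr{a,\nu}/\Phi(\nu)+O(\delta+|a|^2)$. Brouwer's theorem gives $a$ with $|a|\leq C\delta$ and $\Pi v_a=0$. This proves (i).

\emph{Step 3. Proof of \textup{(ii)}.} Let $p\in G_i$ have Euclidean normal $\nu$, and let $x=x(p,r_0)\in\partial U$. Then $p=x*y$ with $y=r_0\nabla h_W(A_x\nu)$. Let $\gamma$ be the gauge of $W$. The function $x'\mapsto\gamma(x'^{-1}*p)$ is at least $d$, so it attains its minimum over $\overline U$ at $x$. Differentiating the identity $\gamma(x'^{-1}*(x'*y))=r_0$, we see that its gradient at $x$ is a negative multiple of the gradient of $x'\mapsto\escpr{x'*y,\nu}$. The latter is $\nu+\tau g(x,\nu)$. Since $U$ is convex, $x$ solves \eqref{eq:fix}, and so $p=\nabla h(\nu)$. This proves (ii). It also follows that $\Sigma$ and $\Sigma_i$ have the same second fundamental form almost everywhere on $G_i$.

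\emph{Step 4. Proof of \textup{(iii)}.} Consider the sets
\[
V=K\cap\{d>\tfrac12\},\qquad V'=\{x:x*(\tfrac12W)\subseteq\Om_i\}.
\]
By Lemma \ref{lm:smp}, $V\subseteq\frac34K$. The set $V'$ is convex, because right translations are affine, and its interior is contained in $V$. Projecting onto $V'$ we obtain
\begin{equation}\label{eq:areas}
\Hau^m(\partial V')\leq\Hau^m(\partial V).
\end{equation}

At each point of $\Sigma_i$ the tangent body of radius $r_0$ is contained in $\Om_i$. The tangent body of radius $\frac12$ then touches $\Sigma_i$ only at that point. Hence the map $x(\cdot,\frac12)$ associated to $\Sigma_i$ is injective, with values in $\partial V'$. Its differential is $M_0(I-R_{1/2}\II)=\frac12M_0(I+O(\delta))$, so its Jacobian is at least $c$.

Every point of $\partial V$ has the form $x(p,\frac12)$, with $p\in\Sigma$ and $\rho(p)\geq\frac12$. For such $p$ and $\frac12<r\leq\rho(p)$, the curve $x(p,r)$ lies in $\{d>\frac12\}$, so it cannot leave $V$. Thus either $p\in G_i$ or $p\in\mathcal B$. Let $\mathcal B_i$ be the set of the points of the second kind. By \eqref{eq:Ebound}, the Jacobian of $x(\cdot,\frac12)$ is at most $C$ on $\mathcal B_i$.

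We apply the area formula to both sides of \eqref{eq:areas}. By Step 3 the two integrals over $G_i$ coincide, and we are left with $\sigma(\Sigma_i\setminus G_i)\leq C\sigma(\mathcal B_i)$. Finally, $\mathcal B_i\subseteq x_i*(2K)$ and the points $x_i$ are uniformly separated. The sets $\mathcal B_i$ therefore have bounded overlap, and (iii) follows.
\end{proof}

The next proposition contains the cancellation between the two terms of the deficit. We set
\[
\eps_i=\sigma(\Sigma_i\setminus G_i)+\int_{\Sigma_i}|H-m|\,d\sigma,
\]
where $H$ is the mean curvature of $\Sigma_i$. By Proposition \ref{prop:lobes},
\begin{equation}\label{eq:sumeps}
\sum_i\eps_i\leq C\sigma(\mathcal B)+\sum_i\int_{G_i}(H-m)\,d\sigma.
\end{equation}

\begin{proposition}\label{prop:cancel}
For every lobe,
\[
\int_{G_i}\big(\eta(N)+\tr(\Lambda(N)E)\big)\,d\sigma+\mathcal S(\Om;G_i)\geq-\omega(\tau)\,\eps_i.
\]
\end{proposition}
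\begin{proof}
The integrand is $O(\tau)$ on $\Sigma_i$, and $\mathcal S\geq0$. If $\eps_i>\sqrt\tau$, the left-hand side is at least $-C\tau\geq-C\sqrt\tau\,\eps_i$. Assume now that $\eps_i\leq\sqrt\tau$. By left-invariance we may take $\Om_i=\Om_v$ as in Proposition \ref{prop:lobes}(i). Set
\[
\mathcal F(v)=\int_{\partial\Om_v}\big(\eta(N)+\tr(\Lambda(N)E)\big)\,d\sigma.
\]
Its integrand is $\tau$ times a smooth function of $\tau$ and of the $2$-jet of $v$. By \eqref{eq:eta}, $\mathcal F(v_\tau)=\D_1(W)$. Taylor's formula and an integration by parts give
\[
\mathcal F(v)=\D_1(W)+\int_{\partial K}g\,w\,d\mu+O(\tau\|w\|_{W^{2,2}}^2),\qquad\|g\|_{C^1}\leq C\tau.
\]
By Lemma \ref{lm:ell}, $\mathcal F(v)=\D_1(W)+O(\tau\eps_i)$. Removing $\Sigma_i\setminus G_i$ from the domain of integration produces another error $O(\tau\eps_i)$.

Since $\Om_i\subseteq\overline\Om$, every chord of $\Om_i$ with both endpoints in $G_i$ is a chord of $\Om$, with the same value of $\Delta$. By Lemma \ref{lm:chordsW},
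\[
\mathcal S(\Om;G_i)\geq\mathcal S(\Om_i;G_i)\geq\D_2(W)-\omega(\tau)\eps_i.
\]
Adding the two estimates and using \eqref{eq:cancel} we conclude.
\end{proof}

\section{The Heintze--Karcher inequality and the Alexandrov theorem}\label{sc:main}

We return to the group $\hh^n$. For large $H$ we set $\tau=2n/H$ and $W_H=\tau W$. This is a convex body of class $C^\infty_+$, whose boundary has constant mean curvature $H$ in $\hh^n$.

\begin{theorem}\label{th:HK}
Let $n\geq1$ and let $K$ satisfy \eqref{hyp}. There are constants $H_0,C>0$, depending only on $K$, with the following property. Let $\Om\subseteq\hh^n$ be a bounded open set with $C^2$ boundary, whose mean curvature is bounded from below by a constant $\bar H\geq H_0$. Then
\[
\D:=\int_{\partial\Om}\Big((2n+1)\|N\|_{K,*}-\escpr{N,T}\escpr{\pi_K(N),T}\Big)\,d\sigma-(2n+2)\,\bar H\,|\Om|\geq0,
\]
and there is an integer $k\geq0$ such that
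\begin{equation}\label{eq:quant}
\big|P_K(\Om)-k\,P_K(W_{\bar H})\big|\leq C\,\D.
\end{equation}
Moreover, $\D=0$ if and only if $\overline\Om$ is a disjoint union of left translates of $W_{\bar H}$.
\end{theorem}
\begin{proof}
We rescale so that $\bar H=m$ and $\tau$ is small. This multiplies $\D$ and $P_K$ by the same factor. Since $H\geq m$ and the lobes are disjoint, Proposition \ref{prop:chords} gives $\D_2(\Om)\geq\sum_i\mathcal S(\Om;G_i)$. We add this to \eqref{eq:D1}, and we apply Lemma \ref{lm:point} and Proposition \ref{prop:cancel}. The result is
\[
\D(\Om)\geq c\,\delta^{m+1}\sigma(\mathcal B)+c\sum_i\int_{G_i}(H-m)\,d\sigma-\omega(\tau)\sum_i\eps_i.
\]
The number $\delta$ has been fixed in terms of $K$. By \eqref{eq:sumeps}, for all sufficiently small $\tau$ we obtain
\begin{equation}\label{eq:final}
\D(\Om)\geq c\Big(\sigma(\mathcal B)+\sum_i\eps_i\Big)\geq0.
\end{equation}

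By Taylor's formula and Lemma \ref{lm:ell}, $|P(\Om_i)-P(W)|\leq C\eps_i$. Hence $\int_{G_i}\Phi(N)\,d\sigma=P(W)+O(\eps_i)$. Together with \eqref{eq:final}, this proves \eqref{eq:quant}, with $k$ equal to the number of lobes.

Suppose that $\D(\Om)=0$. Then $\sigma(\mathcal B)=0$ and $\eps_i=0$ for every $i$. By Lemma \ref{lm:ell}(i), each $\Om_i$ is a left translate of $W$. Moreover, $G_i$ is dense in $\Sigma_i$, and the union of the lobes is dense in $\Sigma$. The hypersurfaces $\Sigma_i$ are therefore the connected components of $\Sigma$. Since $\Om_i\subseteq\overline\Om$, the set $\overline\Om$ is the disjoint union of the bodies $\Om_i$. The converse follows from \eqref{eq:mink}.
\end{proof}

\begin{theorem}\label{th:main}
Let $n\geq1$, let $K$ satisfy \eqref{hyp}, and let $H_0$ be as in Theorem \ref{th:HK}. Every closed, connected, embedded $C^2$ hypersurface in $\hh^n$ with constant mean curvature $H\geq H_0$, with respect to the outer normal, is a left translate of $\partial W_H$.
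\end{theorem}
\begin{proof}
The hypersurface bounds a bounded open set $\Om$. By the Minkowski formula \eqref{eq:mink}, $\Om$ realizes equality in Theorem \ref{th:HK} with $\bar H=H$. Since $\partial\Om$ is connected, $\overline\Om$ is a single translate of $W_H$.
\end{proof}

When $K$ is the Euclidean unit ball, there is an embedded rotational CMC sphere for every $H>0$, see \cite{To,FMP}. By Theorem \ref{th:main}, it is a translate of $\partial W_H$ when $H\geq H_0$. We thus obtain the following answer to the Alexandrov problem.

\begin{corollary}\label{cor:nil}
For every $n\geq1$ there is $H_0(n)$ such that every closed, connected, embedded hypersurface with constant mean curvature $H\geq H_0(n)$ in the standard Riemannian Heisenberg group $\hh^n$ is a rotational sphere. In particular, $\mathrm{Nil}_3$ contains no closed embedded surface of positive genus with constant mean curvature $H\geq H_0(1)$.
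\end{corollary}

\end{document}
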